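\documentclass[a4paper,reqno]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[utf8]{inputenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\def\ep{\varepsilon}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\A{\mathbb{A}}
\def\PP{\mathbb{P}}
\def\cuB{\mathcal{B}}
\def\cuP{\mathcal{P}}
\def\dat{\mathbf{t}}
\def\Tb{T_{\mathrm{bad}}}
\renewcommand{\H}{\mathrm{H}}
\newcommand{\Gm}{\mathbb{G}_m}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\val}{val}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

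\begin{document}

\title{Rational points on diagonal quartic del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Colliot-Th\'el\`ene and Sansuc for all smooth intersections of two diagonal quadrics in $\PP^4$ over $\Q$: the Brauer--Manin obstruction is the only obstruction to the Hasse principle and to weak approximation. There is no condition on the coefficients, and the Brauer group may have order $1$, $2$ or $4$.

The proof is a descent on a pencil of curves of genus $5$ whose Jacobians split into elliptic curves. It uses the recent $2$-converse theorem for elliptic curves over $\Q$ and the Green--Tao--Ziegler theorem for primes with prescribed Frobenius.
\end{abstract}

\maketitle

\section{Introduction}

Whether a quadratic form has a non-trivial rational zero can be read off from its zeros over the completions of $\Q$. For a pair of quadratic forms this is no longer so, not even if both are diagonal. The subject of this paper is the system
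\begin{equation}\label{eq:system}
\begin{cases}
a_1x_1^2+a_2x_2^2+a_3x_3^2+a_4x_4^2+a_5x_5^2=0;\\
b_1x_1^2+b_2x_2^2+b_3x_3^2+b_4x_4^2+b_5x_5^2=0,
\end{cases}
\end{equation}
with rational coefficients satisfying $a_ib_j\neq a_jb_i$ for $i\ne j$. It defines a smooth surface $X\subseteq\PP^4$, which we call a \textit{diagonal quartic del Pezzo surface}. A del Pezzo surface of degree $4$ can be brought into this shape precisely if each of the five singular quadrics containing it is defined over $\Q$.

Birch and Swinnerton-Dyer \cite{BSD} found that a quartic del Pezzo surface can violate the \textit{Hasse principle}: it can have adelic points and no rational point. A diagonal example, taken from \cite[\S 4]{CTS26}, is
\[
\begin{cases}
x_1^2-7x_2^2-2x_3^2+7x_4^2=0;\\
x_5^2-7x_2^2-8x_3^2+63x_4^2=0.
\end{cases}
\]
Both are accounted for by Manin's obstruction \cite{Manin}, that is, by the emptiness of the middle term in
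\[
X(\Q)\subseteq X(\A_\Q)^{\Br}\subseteq X(\A_\Q).
\]
Colliot-Th\'el\`ene and Sansuc \cite{CTSansuc} conjectured that $X(\Q)$ is dense in $X(\A_\Q)^{\Br}$ for every geometrically rational surface. In degree $4$ this is known if $X$ has a conic fibration \cite{CT90}, \cite{Salberger}. It is also known once $X$ has a rational point \cite{SS}, so the difficulty lies in producing the first point.

For this purpose Swinnerton-Dyer \cite{SD} introduced a descent on pencils of genus $1$ curves, which was developed in \cite{CSS}, \cite{Wittenberg} and \cite{VAV}. These works assume Schinzel's hypothesis and the finiteness of Tate--Shafarevich groups, and the pencil has to satisfy a ``condition (D)''. Morgan and Skorobogatov \cite{MS} removed Schinzel's hypothesis for several classes of surfaces, among them the diagonal ones with a trivial Brauer group. They assume the finiteness of Tate--Shafarevich groups for Jacobians of genus $2$.

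The first unconditional results in Picard rank $1$ were obtained by Colliot-Th\'el\`ene and Skorobogatov \cite{CTS26}, after OpenAI \cite{OpenAI} proved that an elliptic curve over $\Q$ of $2^\infty$-Selmer corank at most $1$ has a finite Tate--Shafarevich group. They treat special families, in which the genus $1$ pencil satisfies condition (D) and has all its singular fibres over rational points.

We prove the conjecture for every system \eqref{eq:system}.

\begin{thm}[Thm.~\ref{thm:main}]\label{thm:intro}
Let $X$ be a diagonal quartic del Pezzo surface over $\Q$. Then $X(\Q)$ is dense in $X(\A_\Q)^{\Br}$. In particular, $X(\Q)\neq\emptyset$ if and only if $X(\A_\Q)^{\Br}\neq\emptyset$.
\end{thm}

The group $\Br X/\Br_0X$ has order $1$, $2$ or $4$. Lyczak and Sarapin \cite{LS} showed that in the last case the Brauer group of a surface without rational points is not vertical for any pencil of hyperplane sections. So the genus $1$ methods do not apply directly, even under the two conjectures. They left open whether a rational point exists when none of the three non-trivial classes gives an obstruction. For diagonal surfaces we can now answer this.

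\begin{thm}[Thm.~\ref{thm:consequences}]
Let $X$ be a diagonal quartic del Pezzo surface over $\Q$ with $\#\Br X/\Br_0X=4$. If $X(\A_\Q)^{\beta}\neq\emptyset$ for each of the three non-trivial classes $\beta$, then $X(\Q)\neq\emptyset$.
\end{thm}

It also follows that the solubility of \eqref{eq:system} is decidable. Here is an explicit family to which the theorem applies.

\begin{thm}[Thm.~\ref{thm:example}]
Let $p,r\equiv1\bmod 24$ be primes with $\left(\frac rp\right)=-1$. The surface
\[
\begin{cases}
x_1^2-3x_2^2+3x_3^2-rx_4^2=0;\\
x_2^2-3x_3^2+3rx_4^2-px_5^2=0
\end{cases}
\]
has a Brauer group of order $4$ and no conic fibration, and it has a rational point.
\end{thm}

Let us describe the proof of Theorem~\ref{thm:intro}. In place of hyperplanes we cut $X$ with a pencil of diagonal quadrics through a suitable quadratic point. The members $C_t$ have genus $5$, and their Jacobians are isogenous to products of five elliptic curves with rational $2$-torsion. The gain is that all ten singular fibres lie over rational points, whatever the coefficients are. One cannot expect a rational point on $C_t$, but a divisor of degree $1$ is enough by the theorem of Amer and Brumer.

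Such a divisor is provided by a rational point on a torsor $Z_t$ under a Prym variety, which is isogenous to the product of four of the elliptic curves. In Section~\ref{sec:descent} we make the $2$-Selmer groups of these four curves small at the same time. The Brauer group of $X$ does not interfere with this step, which is why no condition (D) appears. The Tate--Shafarevich group of the Prym variety is then finite, but it need not vanish. In Section~\ref{sec:CT} we make $Z_t$ orthogonal to it under the Cassels--Tate pairing, by prescribing the Frobenius elements of ten primes of bad reduction.

Section~\ref{sec:descent} builds on the method of \cite{SD} and \cite{CSS}. Replacing Schinzel's hypothesis by the Green--Tao--Ziegler theorem goes back to \cite{HSW}, and was combined with that method in \cite{CTS26}. The control of Brauer classes of the generic fibre through Frobenius elements is in the spirit of Harari \cite{Harari} and Harpaz--Wittenberg \cite{HW}. The Cassels--Tate pairing was first varied in Swinnerton-Dyer's method by Harpaz \cite{Harpaz}, and the Amer--Brumer theorem was used in this context in \cite{Wittenberg} and \cite{MS}.

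The $2$-converse theorem, which is a recent preprint, enters only in the last step. Without it the argument proves Theorem~\ref{thm:intro} assuming the finiteness of Tate--Shafarevich groups of elliptic curves over $\Q$. We do not treat other number fields, nor surfaces that cannot be diagonalised over $\Q$. In particular we do not settle the question of \cite{LS} for such surfaces.

\section{Preliminaries}

We begin with some notation. For a finite set $T$ of places containing $\infty$, let $\Z_T$ be the ring of $T$-integers. A \textit{character} of a field $F$ is an element of $\H^1(F,\Q/\Z)$, and quadratic characters are identified with square classes. We write $(\chi,u)$ for the class of a cyclic algebra and $(\chi,u)_v\in\Q/\Z$ for its invariant at $v$. If $\chi$ is unramified at $p$ then $(\chi,u)_p=\val_p(u)\chi(\mathrm{Frob}_p)$. In particular, Hilbert symbols take values in $\frac12\Z/\Z$. As usual, $\Br_0$ and $\Br_1$ denote the constant and the algebraic Brauer classes.

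\subsection*{Diagonal quartic del Pezzo surfaces}

We will use the following standard normal form.

\begin{lem}\label{lem:normalform}
Let $X$ be given by \eqref{eq:system}. There are distinct $\theta_1,\dots,\theta_5\in\Q$, and $\ep_1,\dots,\ep_5\in\Q^\times$ whose product is a square, such that $X$ consists of those $x$ for which there is a polynomial $q_x(u)$ of degree at most $2$ with
\[
q_x(\theta_j)=\ep_jx_j^2\qquad(j=1,\dots,5).
\]
Forgetting $x_k$ makes $X$ a double cover of a smooth quadric $Q_k\subseteq\PP^3$ of discriminant $\ep_k$.
\end{lem}

\begin{proof}
The pencil has a basis $\sum c_jx_j^2$, $\sum c_j\theta_jx_j^2$ with all $c_j\neq0$ and distinct $\theta_j$. Put $\ep_j=c_j\prod_{i\neq j}(\theta_j-\theta_i)$. After scaling all $c_j$ by $\prod\ep_j$, the product of the $\ep_j$ is a square. The description of $X$ is Lagrange interpolation. The coefficients of $Q_k$ are $\ep_j/\prod_{i\neq j,k}(\theta_j-\theta_i)$ for $j\ne k$, and their product is $\ep_k$ up to squares.
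\end{proof}

Let $\iota_k$ be the automorphism of $X$ which changes the sign of $x_k$. The map $X\to\PP^2$, $x\mapsto q_x$, is the quotient by all sign changes, and it is branched along the five lines $q(\theta_j)=0$. From now on $e$ denotes one of the ten subsets $\{i,j\}\subseteq\{1,\dots,5\}$ of size $2$. The two corresponding lines meet in the point $(u-\theta_i)(u-\theta_j)$, which we call the \textit{node} $e$.

\subsection*{Elliptic curves}

Let $E$ be the curve $y^2=(x-c_1)(x-c_2)(x-c_3)$ over a field $F$ of characteristic $0$. Then $\H^1(F,E[2])=E[2]\otimes F^\times$. For a class $\eta$ in this group and $\tau\in E[2]$, the Weil pairing gives $\langle\eta,\tau\rangle\in F^\times/F^{\times2}$. The Kummer class $\eta$ of a point $(x,y)$ with $y\ne0$ satisfies $\langle\eta,(c_i,0)\rangle=x-c_i$.

Over $\Q_v$ the Kummer image is isotropic for the local Tate pairing and is locally constant in the $c_i$. For an odd prime it has order $4$, and in the case of good reduction it consists of the unramified classes.

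\begin{lem}\label{lem:kummer}
Let $F=\Q_p$ with $p$ odd.
\begin{enumerate}
\item[(a)] Suppose that $\val_p(c_1-c_2)=1$ and that $c=c_1-c_3$ is a unit. Put $\tau=(c_3,0)$. Then $\eta$ lies in the Kummer image if and only if $\val_p(\eta)=n\tau$ and $\langle\eta,\tau\rangle=c^n$ for some $n\in\F_2$.
\item[(b)] If all differences $c_i-c_j$ with $i\ne j$ lie in $p\Q_p^{\times2}$, then the Kummer image is $E[2]\otimes p$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a) we may take $c_1=0$. If $\val_p(x)\le0$ then $x(x-c_2)$ is a square and $\val_p(x)$ is even, so the condition holds with $n=0$. If $\val_p(x)>0$ then $x-c_3\equiv c\bmod p$, and both $x$ and $x-c_2$ have odd valuation, so it holds with $n=1$. The group described has order $4$, so it is the whole image. In (b) the $2$-torsion points already give four classes.
\end{proof}

\begin{thm}[OpenAI \cite{OpenAI}]\label{thm:converse}
Let $E/\Q$ be an elliptic curve with a rational point of order $2$. If its $2^\infty$-Selmer group has corank at most $1$, then $\Sha(E)$ is finite.
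\end{thm}

Suppose that all of $E[2]$ is rational and that $\dim\Sel_2(E)\le3$. Then the theorem applies. The dimension of $\Sha(E)[2]$ is then even and at most $1$, so $\Sha(E)$ is finite of odd order. See also \cite[Cor.~1.3]{CTS26}.

\subsection*{Prime values of linear forms}

Frei, K\"onig and Tinkov\'a extended the theorem of Green, Tao and Ziegler to primes with prescribed Frobenius. We need only the qualitative form of their asymptotic formula.

\begin{thm}[{\cite[Thm.~1.4]{FKT}}]\label{thm:FKT}
Let $f_1,\dots,f_r\colon\Z^2\to\Z$ be affine-linear forms whose linear parts are pairwise independent and are all positive at some real point. Let $M/\Q$ be a finite Galois extension and let $\sigma_1,\dots,\sigma_r\in\Gal(M/\Q)$. Assume that $\prod f_i$ has no fixed prime divisor. Assume also that for some $n_0\in\Z^2$ each $f_i(n_0)$ is positive and prime to the discriminant of $M$, and that its Artin symbol in the maximal abelian subfield of $M$ is the restriction of $\sigma_i$. Then for some $n\in\Z^2$ the $f_i(n)$ are distinct primes with Frobenius conjugate to $\sigma_i$.
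\end{thm}

For $M=\Q$ the next statement is essentially \cite[Prop.~1.2]{HSW}.

\begin{pro}\label{pro:primes}
Let $T$ be a finite set of places containing $\infty$ and all primes up to $r$. Let $B_1,\dots,B_r$ be pairwise non-proportional binary linear forms over $\Z_T$ which are non-zero modulo every prime outside $T$. For $v\in T$ let $t_v\in\Q_v^2$ be such that all $B_i(t_v)\ne0$. Let $M/\Q$ be a finite Galois extension unramified outside $T$, and let $\sigma_i\in\Gal(M/\Q)$ satisfy
\begin{equation}\label{eq:compatible}
\chi(\sigma_i)=-\sum_{v\in T}(\chi,B_i(t_v))_v
\end{equation}
for all characters $\chi$ of $\Gal(M/\Q)$. Then there is a $t\in\Z_T^2$, arbitrarily close to $t_v$ at the finite $v\in T$, such that $B_i(t)$ has the sign of $B_i(t_\infty)$ and lies in $p_i\Z_T^\times$. Here the $p_i\notin T$ are distinct primes with Frobenius conjugate to $\sigma_i$.
\end{pro}

\begin{proof}
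Take $t_0\in\Z_T^2$ very close to $t_v$ at the finite places of $T$, and let $m$ be a high power of the product of these primes. Let $u_i\in\Z_T^\times$ have the sign of $B_i(t_\infty)$ and the valuations of the $B_i(t_v)$. The forms $f_i(n)=B_i(t_0+mn)/u_i$ have integer coefficients and take values prime to $T$. No prime $p\notin T$ is a fixed divisor of their product, since $r$ lines do not cover $\F_p^2$. By global reciprocity, \eqref{eq:compatible} is the condition on the Artin symbols in Theorem~\ref{thm:FKT}.
\end{proof}

\section{A pencil of curves of genus $5$}\label{sec:pencil}

Until the proof of Theorem~\ref{thm:main} we assume that $X(\A_\Q)^{\Br}\neq\emptyset$ and that none of the $\ep_k$ is a square.

\subsection{The base point}

Let $\hat X\subseteq\A^5\setminus\{0\}$ be the cone over $X$. Geometrically it has only constant units. Its geometric Picard group is the quotient of $\Pic\bar X$ by the hyperplane class, and this is torsion-free because $\bar X$ contains lines. Hence $\Br_1\hat X/\Br_0\hat X$ is finite. We fix a finite subgroup $\cuB\subseteq\Br_1\hat X$ which maps onto it.

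A point $\xi=(\xi_1,\dots,\xi_4)$ on the cone over $Q_5$ determines a polynomial $q_0$ of degree at most $2$ and a number $a$ by
\[
q_0(\theta_j)=\ep_j\xi_j^2\quad(j\le4),\qquad q_0(\theta_5)=\ep_5a.
\]
The following proposition is the only place where the Brauer--Manin condition is used.

\begin{pro}\label{pro:basepoint}
There are a finite set of places $S$, primes $\ell,\ell'\notin S$ and a point $\xi\in\Z_S^4$ on the cone over $Q_5$ with the following properties.
\begin{enumerate}
\item[(a)] The set $S$ contains $\infty$ and all primes below $100$. We have $\theta_j\in\Z_S$ and $\ep_j,\theta_i-\theta_j\in\Z_S^\times$ for $i\ne j$. The classes in $\cuB$ extend to the punctured cone over $\Z_S$.
\item[(b)] For $v\in S$ there are square roots $\alpha_v\in\Q_v^\times$ of $a$ such that $\sum_{v\in S}\inv_v\beta(\xi,\alpha_v)=0$ for all $\beta\in\cuB$.
\item[(c)] No prime outside $S$ divides two of the five numbers $q_0(\theta_j)$.
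\item[(d)] All $S$-units are squares modulo $\ell$, and $a\in\ell^2\Z_\ell^{\times2}$.
\item[(e)] We have $\val_{\ell'}(a)=1$. Modulo $\ell'$, the only line through two nodes which contains $q_0$ is the line $q(\theta_5)=0$.
\end{enumerate}
Moreover, $\ell'$ can be taken arbitrarily large.
\end{pro}

\begin{proof}
The quadric $Q_5$ has a rational point by the Hasse--Minkowski theorem. So in suitable coordinates it is given by $y_1y_2=\mathrm N_{K/\Q}(y_3)$, where $K=\Q(\sqrt{\ep_5})$. We parametrise its cone by
\[
\xi\colon\A^4=R_{K/\Q}\A^2\to\A^4,\qquad(w_1,w_2)\mapsto(\mathrm Nw_1,\mathrm Nw_2,w_1\bar w_2).
\]
The open set $W=\{\xi(w)\neq0\}$ has a complement of codimension $2$. It is a torsor over the punctured cone under the norm one torus, and a torsor over $Q_5$ under $R_{K/\Q}\Gm$. Hence $Y=X\times_{Q_5}W$ is smooth and birational to $X\times\A^2$, and it maps to $\hat X$.

Let $\Delta\subseteq\A^4$ be the locus where two of the $q_0(\theta_j)$ vanish. It has codimension $2$, because $Q_5\to\PP^2$ is finite. Choose $S$ so that (a) holds, the above torsors extend over $\Z_S$, and $\Delta(\F_p)\neq\F_p^4$ for $p\notin S$. Now apply Harari's formal lemma \cite[Cor.~2.6.1]{Harari} to $Y$ and $\cuB$. After enlarging $S$ we obtain points of $Y(\Q_v)$ for $v\in S$ on which the invariants of every $\beta\in\cuB$ add up to zero. We may assume that $x_5\ne0$ at these points. Let $w_v$ be their images in $W$.

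Take two large primes $\ell$ and $\ell'$ such that all $S$-units are squares modulo $\ell$. The curve $q(\theta_5)=0$ on $Q_5$ is smooth of genus $1$. By Hasse's bound it has a point modulo each of the two primes whose image in $\PP^2$ is on no other line through two nodes. By Hensel's lemma these lift to points of the cone with $a=\ell^2$ and $a=\ell'$ respectively. By Lang's theorem they lift further to $w_\ell\in W(\Z_\ell)$ and $w_{\ell'}\in W(\Z_{\ell'})$.

Ekedahl's sieve \cite{Ekedahl} gives a $w\in\Z_S^4$ which is close to $w_v$ at the finite places of $S\cup\{\ell,\ell'\}$, lies in a narrow cone around $w_\infty$, and avoids $\Delta$ modulo all other primes. Scaling by a positive real number does not change real invariants. So $\xi=\xi(w)$ has the required properties.
\end{proof}

By quadratic reciprocity $\ell$ is a square in $\Q_v$ for all $v\in S$. We put $\xi_5=\sqrt a$ and $L=\Q(\sqrt a)$, and we consider the points
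\[
P=(\xi_1:\dots:\xi_5)\in X(L)\quad\text{and}\quad s=(\xi_1:\dots:\xi_4)\in Q_5(\Q).
\]
All $\xi_j$ are non-zero by (c) and (e).

\subsection{The fibres}

Complete $q_0$ to a basis $q_0,q_1,q_2$ of the polynomials of degree at most $2$ over $\Z_S$. For $t=(t_1,t_2)$ put $q_t=t_1q_1+t_2q_2$ and
\[
B_{ij}(t)=q_0(\theta_i)q_t(\theta_j)-q_0(\theta_j)q_t(\theta_i).
\]
We write $B_e=B_{ij}$ if $e=\{i,j\}$ and $i<j$. This linear form vanishes precisely if the line through $q_0$ and $q_t$ contains the node $e$. By (c) the ten forms $B_e$ are non-zero modulo every prime outside $S$, and by (e) they are pairwise non-proportional. Let $t_e\in\Z_S^2$ be a primitive zero of $B_e$, and let $U\subseteq\PP^1$ be the complement of these ten points. For $p\notin S$ we call $t\in\Z_p^2$ \textit{good} if all $B_e(t)$ are units. Good vectors exist for every such $p$.

Let $C_t\subseteq X$ be the inverse image of the line through $q_0$ and $q_t$. These curves are the fibres of a morphism $\tilde X\to\PP^1$, where $\tilde X$ is the blow-up of $X$ in the sixteen points $(\pm\xi_1:\dots:\pm\xi_5)$. Over $U$ the fibres are smooth intersections of three diagonal quadrics, so they have genus $5$. The fibre over $t_{ij}$ is the union of the two hyperplane sections
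\[
\Gamma_{ij}^\pm\colon\ \xi_jx_i=\pm\xi_ix_j.
\]
They are smooth curves of genus $1$, and $P$ lies on $\Gamma_{ij}^+$ only. They are defined over $\Q$ if $i,j\le4$, and otherwise they are defined over $L$ and conjugate.

For $t\in U$ let $\pi_k\colon C_t\to D_k$ be the quotient by $\iota_k$. This is a ramified double cover of a curve of genus $1$. Let $J$ and $E_k$ be the Jacobians of $C_t$ and $D_k$. We leave their dependence on $t$ implicit. Since $s$ lies on $D_5$ we can define
\[
\cuP=\ker(\pi_{5*}\colon J\to E_5),\qquad Z_t=\{z\in\Pic^1_{C_t}\mid\pi_{5*}z=[s]\}.
\]
As $\pi_5$ is ramified, $\pi_5^*$ is injective and $\cuP$ is an abelian fourfold with dual $\cuP^\vee=J/\pi_5^*E_5$. The variety $Z_t$ is a torsor under $\cuP$ with the $L$-point $[P]$. Finally, put $A=E_1\times\dots\times E_4$. The splitting of $J$ in the next lemma is classical, see for example \cite{ALR} and \cite{Stoll}.

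\begin{lem}\label{lem:fibres}
\
\begin{enumerate}
\item[(a)] The curve $E_k$ has an equation $y^2=(x-c_1)(x-c_2)(x-c_3)$ in which the three differences of the $c$'s are, up to sign, the numbers $\ep_kB_{ij}(t)B_{gh}(t)$ with $\{g,h,i,j,k\}=\{1,\dots,5\}$.
\item[(b)] The maps $\psi=\sum\pi_k^*\colon A\to\cuP^\vee$ and $\varphi=(\pi_{k*})\colon\cuP^\vee\to A$ are isogenies with $\varphi\psi=2$.
\item[(c)] If $t\in\Z_p^2$ is good, then $C_t$ has good reduction, and $C_t$ and $Z_t$ have $\Q_p$-points.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By symmetry take $k=5$. The curve $D_5$ is given by $\ep_jx_j^2=v_j$ for $j\le4$, where the $v_j$ are binary linear forms with $\det(v_i,v_j)=B_{ij}(t)$. The even sign changes act freely, hence as the translations by $E_5[2]$. So the quotient $w^2=\ep_5v_1v_2v_3v_4$ also has Jacobian $E_5$. On this quotient consider the three functions $\ep_5B_{j4}B_{h4}v_i/v_4$ with $\{h,i,j\}=\{1,2,3\}$. Their product is a square, and their differences are the stated constants by the Pl\"ucker relations. We take them as the $x-c_i$.

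(b) The embedding $C_t\subseteq\PP^4$ is canonical. The differential corresponding to $x_j$ is fixed by $\iota_j$ and negated by the other $\iota_k$. Hence $\pi_{k*}\pi_j^*=0$ for $j\neq k$, while $\pi_{k*}\pi_k^*=2$.

(c) The five branch points of $C_t\to\PP^1$ stay distinct modulo $p$. So $C_t$ has good reduction, and it has a point by Weil's bound since $p>100$. The map $\pi_5$ reduces to a ramified double cover, so $Z_t$ extends to a torsor under an abelian scheme over $\Z_p$. It has a point by Lang's theorem.
\end{proof}

For $k\notin e$ exactly two of the $c$'s of $E_k$ coincide at $t_e$, say $c_1$ and $c_2$. We then put
\[
\tau_{k,e}=(c_3,0)\in E_k[2],\qquad c_{k,e}=(c_1-c_3)(t_e)\in\Q^\times.
\]
For $e\neq e'$ we have $\tau_{k,e}=\tau_{k,e'}$ if and only if $e$ and $e'$ are disjoint.

\subsection{Local data}

Fix a finite set of places $\Sigma\supseteq S\cup\{\ell,\ell'\}$ such that $a$ and all $B_e(t_{e'})$ with $e\neq e'$ are $\Sigma$-units. Then so are the $c_{k,e}$.

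\begin{lem}\label{lem:initial}
There are $t_v\in\Q_v^2$ for $v\in\Sigma$, with all $B_e(t_v)\neq0$, such that
\begin{enumerate}
\item[(a)] $t_p$ is good for all $p\in\Sigma\setminus(S\cup\{\ell\})$,
\item[(b)] at $t_\ell$ the Kummer image of $E_k$ over $\Q_\ell$ is $E_k[2]\otimes\ell$ for $k\le4$, and
\item[(c)] $\sum_{v\in\Sigma}(a,B_e(t_v))_v=0$ and $\sum_{v\in\Sigma}(\ell,B_e(t_v))_v=\frac12$ for all $e$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $t_v$ arbitrarily for $v\in S$, and choose any good $t_p$ for the other $p\neq\ell,\ell'$.

Let $n$ be a non-square unit of $\Z_\ell$. We have $q_0\equiv(u-\theta_5)m_0\bmod\ell$ with $\deg m_0\le1$. Choose $m_1$ of degree at most $1$ with $m_0(u)m_1(u')-m_0(u')m_1(u)\equiv n(u-u')\bmod\ell$. Let $t_\ell$ be such that $q_{t_\ell}$ equals $(u-\theta_5)m_1+\ell n$ up to a multiple of $q_0$. For $i,j\le4$ we get
\begin{align*}
B_{ij}(t_\ell)&\equiv n(\theta_i-\theta_j)(\theta_i-\theta_5)(\theta_j-\theta_5)\bmod\ell,\\
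B_{i5}(t_\ell)&\equiv\ell n\ep_i\xi_i^2\bmod\ell^2.
\end{align*}
So these numbers have the square classes $n$ and $\ell n$. Lemma~\ref{lem:kummer}(b) now gives (b). The second formula in (c) also follows, as only $v=\ell$ contributes to it.

Only primes $p\notin S$ with $\val_p(a)$ odd contribute to the first sum. At such a prime $B_{i5}(t)\equiv\ep_i\xi_i^2q_t(\theta_5)\bmod p$. We have $\sum_{p\notin S}(a,\ep_i)_p=0$, since $a$ is a square at the places of $S$. So the sum is the same for the four pairs $e=\{i,5\}$. Modulo $\ell'$ the form $B_{15}$ and the six forms $B_{ij}$ with $i,j\le4$ are pairwise non-proportional. As $\ell'$ is large, Weil's bound allows us to prescribe their seven Legendre symbols at $t_{\ell'}$. We do this so that all the sums vanish.
\end{proof}

We fix these $t_v$ once and for all.

\begin{defi}
A \textit{datum} is a family $\dat=(t_v)_{v\in T}$ which extends $(t_v)_{v\in\Sigma}$ to a finite set $T$ such that, for each $p\in T\setminus\Sigma$, the vector $t_p\in\Z_p^2$ is either good or \textit{of type $e$} for some $e$. The latter means that $a$ and $\ell$ are squares modulo $p$, that $t_p\equiv t_e\bmod p$, and that $\val_pB_e(t_p)=1$. We let $\Tb$ consist of $S$, $\ell$ and the primes of some type.

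A \textit{realisation} of $\dat$ is a $t\in\Z_T^2$ with $B_e(t)\in p_e\Z_T^\times$ for ten distinct primes $p_e\notin T$, such that $B_e(t)$ has the sign of $B_e(t_\infty)$ and $t$ is close to $t_v$ at the finite $v\in T$. Here ``close'' includes that $t$ is integral where $t_v$ is, and that the valuations and square classes of the $B_e$ and the Kummer images of the $E_k$ are those at $t_v$.
\end{defi}

Realisations exist by Proposition~\ref{pro:primes}. If we enlarge a datum by good vectors, then a realisation of the new datum is also one of the old datum. The formulas in Lemma~\ref{lem:initial}(c) remain true with $T$ in place of $\Sigma$. By reciprocity, every realisation therefore satisfies
\begin{equation}\label{eq:symbols}
\Big(\frac a{p_e}\Big)=1\quad\text{and}\quad\Big(\frac\ell{p_e}\Big)=-1.
\end{equation}
So at every place either $a$ is a square or $t$ is good. It follows that $C_t$ and $Z_t$ are everywhere locally soluble. As $Z_t$ has a quadratic point, we obtain a class $[Z_t]\in\Sha(\cuP)[2]$.

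\section{Simultaneous descent on four elliptic curves}\label{sec:descent}

The goal of this section is the following proposition.

\begin{pro}\label{pro:selmer}
There is a datum such that $\dim\Sel_2(E_k)\le3$ for $k=1,\dots,4$ at each of its realisations.
\end{pro}

We first express the Selmer groups in terms of the datum. The purpose of the prime $\ell$ is to make Selmer classes homogeneous of even degree in $t$.

\begin{lem}\label{lem:even}
Let $t$ be a realisation of a datum and let $\Theta$ be a quotient of $A[2]$. Suppose that at each place $\eta\in\H^1(\Q,\Theta)$ is the image of a Kummer class of $A$. Then
\[
\eta=\eta_0+\sum_e\nu_e\otimes B_e(t),
\]
where $\eta_0\in\Theta\otimes\Z_{\Tb}^\times$, each $\nu_e$ lies in the image of the span of the $\tau_{k,e}$ with $k\le4$, and $\sum\nu_e=0$.
\end{lem}

\begin{proof}
Take $\nu_e=\val_{p_e}(\eta)$. Everything but the last claim follows from Lemma~\ref{lem:kummer}(a) and the good reduction of $A$ outside $\Tb$ and the $p_e$.

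Let $f\colon\Theta\to\F_2$ be linear and consider the symbols $(\ell,f(\eta))_v$. They vanish at $v=\ell$ by Lemma~\ref{lem:initial}(b), since $(\ell,\ell)_\ell=0$. They vanish at the other places of $\Tb$, where $\ell$ is a square, and at the primes where $t$ is good. By \eqref{eq:symbols} the symbol at $p_e$ is $\frac12f(\nu_e)$. Reciprocity gives $f(\sum\nu_e)=0$.
\end{proof}

Fix $k\le4$. We drop $k$ from $\tau_{k,e}$ and $c_{k,e}$, and let $e$ run through the six pairs not containing $k$. Consider the group of expressions
\begin{equation}\label{eq:generic}
y=y_0+\sum_en_e\tau_e\otimes B_e,\qquad y_0\in E_k[2]\otimes\Q^\times,\quad n_e\in\F_2,\quad\sum_en_e\tau_e=0.
\end{equation}
The value $y(t)$ does not change if $t$ is scaled. We define homomorphisms $r_e$ with values in $\Q^\times/\Q^{\times2}$ by
\[
r_e(y)=c_e^{n_e}\,\langle y_0,\tau_e\rangle\prod_{\#(e\cap e')=1}B_{e'}(t_e)^{n_{e'}}.
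\]
For a datum $\dat$, let $\Sel_k(\dat)$ be the finite group of those $y$ with $y_0\in E_k[2]\otimes\Z_T^\times$ for which
\begin{enumerate}
\item[\textbf{(S1)}] $y(t_v)$ lies in the Kummer image for all $v\in T$, and
\item[\textbf{(S2)}] $\sum_{v\in T}(r_e(y),B_e(t_v))_v=0$ for all $e$.
\end{enumerate}

Let $t$ be a realisation. Modulo $p_e$ it is proportional to $t_e$. So by Lemma~\ref{lem:kummer}(a), the class $y(t)$ is in the Kummer image at $p_e$ if and only if $r_e(y)$ is a square modulo $p_e$. By reciprocity this is condition (S2) for $e$. Together with Lemma~\ref{lem:even} for $\Theta=E_k[2]$, this shows that evaluation at $t$ is an isomorphism
\begin{equation}\label{eq:selmer}
\Sel_k(\dat)\cong\Sel_2(E_k).
\end{equation}

A prime of type $e$ is a bad prime for three of the five elliptic curves, so it may enlarge one Selmer group while it reduces another. We avoid this by adding three primes at a time.

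\begin{lem}\label{lem:reduce}
Suppose that $r_{e_1}(y_1)\notin\langle a,\ell\rangle\subseteq\Q^\times/\Q^{\times2}$ for some $k\le4$, some $y_1\in\Sel_k(\dat)$ and some $e_1$. Then there is a datum $\dat'$ with $\dim\Sel_\kappa(\dat')\le\dim\Sel_\kappa(\dat)$ for all $\kappa\le4$, and with strict inequality for $\kappa=k$.
\end{lem}

\begin{proof}
Write $\{1,\dots,5\}=\{g,h,i,j,k\}$ with $e_1=\{i,j\}$, and put $e_2=\{i,g\}$ and $e_3=\{i,h\}$. Choose a prime $\varpi_1\notin T$ modulo which $a$ and $\ell$ are squares and $r_{e_1}(y_1)$ is not. Next choose primes $\varpi_2,\varpi_3\notin T$ modulo which all $T$-units are squares, such that any two of $\varpi_1,\varpi_2,\varpi_3$ are non-residues of each other. Then $\varpi_2$ and $\varpi_3$ are squares in $\Q_v$ for all $v\in T$. Define $\dat'$ by adding a vector of type $e_\mu$ at $\varpi_\mu$ for $\mu=1,2,3$.

Let $y'\in\Sel_\kappa(\dat')$. By (S1) at the new primes we can write
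\[
y'=y+\sum_{\mu}m_\mu\tau_{e_\mu}\otimes\varpi_\mu,
\]
where the constant term of $y$ lies in $E_\kappa[2]\otimes\Z_T^\times$, and where we put $m_\mu=0$ if $\kappa\in e_\mu$. If $\kappa\notin e_\mu$, then (S1) at $\varpi_\mu$ says that $r_{e_\mu}(y')c_{e_\mu}^{m_\mu}$ is a square modulo $\varpi_\mu$. For $\mu=1,2,3$ this reads respectively:
\begin{enumerate}
\item $r_{e_1}(y)c_{e_1}^{m_1}$ is a square modulo $\varpi_1$ if and only if $m_2=m_3$;
\item $m_1=m_3$;
\item $m_1=m_2$.
\end{enumerate}
We claim that $m_1=0$ and that $y$ determines $y'$.

\noindent\textbf{Case 1.} $\kappa\in\{i,j\}$. For $\kappa=i$ all $m_\mu$ vanish by definition. For $\kappa=j$ we have $m_1=0$, and (2) and (3) give $m_2=m_3=0$.

\noindent\textbf{Case 2.} $\kappa\in\{g,h\}$, say $\kappa=g$. Then $m_2=0$. So $m_1=0$ by (3), and (1) determines $m_3$ in terms of $y$.

\noindent\textbf{Case 3.} $\kappa=k$. Now $m_1=m_2=m_3$. Let $t'$ be a realisation of $\dat'$ with primes $p'_e$. The element $y_1$ satisfies the conditions defining $\Sel_k(\dat')$, except for (S1) at $\varpi_1$ and (S2) for $e_1$. So $y_1(t')$ is in the Kummer image at all places but $\varpi_1$ and $p'_{e_1}$. At these two primes it differs from a Kummer class by $\tau\otimes n$, where $n$ is a non-square unit and $\tau\neq0,\tau_{e_1}$. The valuations of $y'(t')$ at the two primes differ by $m_1\tau_{e_1}$. Hence the sum of the local Tate pairings of $y_1(t')$ and $y'(t')$ is $\frac12m_1$. By reciprocity all $m_\mu$ vanish.

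This proves the claim. Next we check that $y\in\Sel_\kappa(\dat)$. As $m_1=0$, the elements $y$ and $y'$ agree at all places of $T$, which gives (S1). For (S2) we need that $(r_e(y'),B_e(t_{\varpi_\mu}))_{\varpi_\mu}=0$ for all $\mu$. If $e=e_\mu$ then the first entry is a square, by (S1) for $y'$. If $e\neq e_\mu$ then both entries are units for $\mu=1$, and the second entry is a square for $\mu=2,3$.

So $y'\mapsto y$ is an injection $\Sel_\kappa(\dat')\to\Sel_\kappa(\dat)$. For $\kappa=k$ its image does not contain $y_1$, by (1).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:selmer}]
Choose $\dat$ such that $\sum_{k\le4}\dim\Sel_k(\dat)$ is minimal, and fix $k\le4$. By Lemma~\ref{lem:reduce} every $r_e$ maps $\Sel_k(\dat)$ into $\langle a,\ell\rangle$. The vectors $(n_e)$ allowed in \eqref{eq:generic} form a space of dimension $4$. By \eqref{eq:selmer} it is enough to show that the map $y\mapsto(n_e)$ from $\Sel_k(\dat)$ to this space is injective and not surjective.

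Suppose that all $n_e$ vanish. Then $r_e(y)=\langle y_0,\tau_e\rangle$ has even valuation at $\ell'$ by (S1), so it lies in $\langle\ell\rangle$. It is not $\ell$, by (S2) and Lemma~\ref{lem:initial}(c). As this holds for all $e$, we get $y=0$.

Now write $\{1,\dots,5\}=\{g,h,i,j,k\}$, and suppose that some $y\in\Sel_k(\dat)$ has $n_e=1$ exactly for $e=\{i,j\}$ and $e=\{g,h\}$. Put $F=B_{ij}B_{gh}$. Since $\tau_{ig}=\tau_{jh}$ we have
\[
r_{ig}(y)\,r_{jh}(y)=F(t_{ig})F(t_{jh}).
\]
To compute $F(t_e)$ up to squares we may replace $q_t$ by the node $e$. With $R=(\theta_j-\theta_i)(\theta_j-\theta_g)(\theta_h-\theta_i)(\theta_h-\theta_g)$ this gives
\[
F(t_{ig})=q_0(\theta_i)q_0(\theta_g)R\quad\text{and}\quad F(t_{jh})=q_0(\theta_j)q_0(\theta_h)R.
\]
The product is $a\ep_k$ up to squares, so $\ep_k\in\langle a,\ell\rangle$. Since $\ep_k$ is a unit at $\ell$ and $\ell'$, it must be a square. This contradicts our assumption.
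\end{proof}

\section{The Cassels--Tate pairing}\label{sec:CT}

We now fix a datum $\dat$, and with it the four Selmer groups. We are still free to prescribe the Frobenius elements of the primes $p_e$ in non-abelian extensions of $\Q$. This turns out to be enough to control $[Z_t]$.

\begin{pro}\label{pro:orthogonal}
The datum $\dat$ has a realisation $t$ such that $[Z_t]\in\Sha(\cuP)$ is orthogonal, under the Cassels--Tate pairing, to the kernel of $\varphi\colon\Sha(\cuP^\vee)\to\Sha(A)$.
\end{pro}

Write $\tilde X_U$ for the inverse image of $U$ in $\tilde X$. We call $\beta\in\Br_1\tilde X_U$ \textit{admissible} if its order is a power of $2$, and its restriction to $C_t$ is constant whenever $p\notin\Tb$ and $t\in\Z_p^2$ is good. We will need two lemmas on such classes.

\begin{lem}\label{lem:lift}
There is a finite group $\Lambda$ of admissible classes with the following property. For each realisation $t$, every element of the kernel of $\Sha(\cuP^\vee)\to\Sha(A)$ lifts to a class in $\H^1(\Q,J)$ which has the same image in $\H^1(\Q,\Pic\bar C_t)$ as some $\beta\in\Lambda$.
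\end{lem}

\begin{proof}
Let $N=\sum_{k=1}^5\pi_k^*E_k[2]$, a constant subgroup scheme of the relative Jacobian over $U$. Let $N_e\subseteq N$ be spanned by the $\pi_k^*\tau_{k,e}$ with $k\notin e$. Consider the finitely many classes
\[
y=y_0+\sum_e\nu_e\otimes B_e\in\H^1(U,N),\qquad y_0\in N\otimes\Z_{\Tb}^\times,\quad\nu_e\in N_e,\quad\sum\nu_e=0.
\]
The Hochschild--Serre spectral sequence gives $\H^3(U,\Gm)=\H^3(\Q,\bar\Q^\times\times\Z^9)$, which is zero by class field theory. So by the Leray spectral sequence the image of $y$ in $\H^1(U,\Pic_{\tilde X_U/U})$ comes from a class $\beta_y\in\Br\tilde X_U$. We may take it of $2$-power order. Let $\Lambda$ be generated by the $\beta_y$.

Let $F$ be the completion of $\bar\Q(\PP^1)$ at $t_e$. Over $F$ the class $y$ is $\nu_e$ tensored with a uniformiser. For $\tau_{k,e}$ in place of $\nu_e$, this is the Kummer class of a $2$-torsion point of $E_k$. So $y$ vanishes in $\H^1(F,J)$, and $\beta_y$ vanishes over $F$ because $\Br F=0$. Hence over $\bar\Q$ the class $\beta_y$ is unramified on the rational surface $\tilde X$, and therefore it is zero. This shows that $\beta_y$ is algebraic. If $p\notin\Tb$ and $t\in\Z_p^2$ is good, then $y(t)$ is unramified and $J$ has good reduction. So $y(t)$ vanishes in $\H^1(\Q_p,J)$, and $\beta_y$ is admissible.

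Now let $t$ be a realisation and put $\Theta=\ker\varphi=\psi(A[2])$. An element of the kernel in the statement comes from a class $\eta\in\H^1(\Q,\Theta)$ to which Lemma~\ref{lem:even} applies. Lift its constant term and its $\nu_e$ to $A[2]$, and map them to $N$. Then $\sum\nu_e$ is a $2$-torsion point of $\pi_5^*E_5$. If it is non-zero then it equals $\pi_5^*\tau_{5,e}$ for some $e$, and we add this element to $\nu_e$. We obtain a class $y$ as above, and $y(t)$ has the same image in $\H^1(\Q,\cuP^\vee)$ as $\eta$.
\end{proof}

For $v\in\Tb$ let $P_v\in X(\Q_v)$ be the image of $P$ under an embedding $L\to\Q_v$. For $v\in S$ we use the embedding $\sqrt a\mapsto\alpha_v$ of Proposition~\ref{pro:basepoint}(b).

\begin{lem}\label{lem:key}
Let $\beta$ be an admissible class which is unramified on $\tilde X$ outside the six curves $\Gamma_{ij}^-$ with $i,j\le4$. After subtracting a constant class from $\beta$, the following hold.
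\begin{enumerate}
\item[(a)] The class $\beta$ vanishes on $C_t(\Q_p)$ whenever $p\notin\Tb$ and $t\in\Z_p^2$ is good.
\item[(b)] $\sum_{v\in\Tb}\inv_v\beta(P_v)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
In this proof all indices are at most $4$. The curve $\Gamma_{ij}^-$ is cut out on $X$ by $\lambda_{ij}=\xi_jx_i+\xi_ix_j$. Since $\beta$ is algebraic, its residue along this curve is a character $\omega_{ij}$ of $\Q$. By purity we have on the cone $\hat X$
\begin{equation}\label{eq:cone}
\beta=\hat\beta+\sum_{i<j}(\omega_{ij},\lambda_{ij})
\end{equation}
with $\hat\beta\in\Br_1\hat X$. We subtract a constant of $2$-power order so that $\hat\beta\in\cuB$.

For $I\subseteq\{1,\dots,4\}$ let $P^I$ and $s^I$ be obtained from $P$ and $s$ by changing the signs of the coordinates in $I$. The product $\lambda_{ij}(\xi_jx_i-\xi_ix_j)$ comes from a linear form on the line through $q_0$ and $q_t$. This form vanishes at $q_0$, and it is non-zero for $t\in U$. So on a smooth fibre $D_5$ the zeros of $\lambda_{ij}$ are simple, and they are the points $s^I$ for which $I$ contains exactly one of $i$ and $j$. Put
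\[
\omega(I)=\sum_{i\in I,\ j\notin I}\omega_{ij}.
\]

\noindent\textbf{Step 1.} \textit{All $\omega(I)$ vanish.} The residue of $\beta$ along the exceptional curve over $P^I$ is the restriction of $\omega(I)$ to $L$. This residue is zero, so $\omega(I)$ is $0$ or $a$. As $a$ is ramified at $\ell'$, it suffices to show that $\omega(I)$ is not.

Take a good $t\in\Z_{\ell'}^2$ and work over the maximal unramified extension of $\Q_{\ell'}$. There $\beta$ vanishes on $C_t$, because it is admissible. Let $n\ge2$ be a power of $2$ killing all $\omega_{ij}$, and identify $\omega_{ij}$ with the Kummer character of an $n$-th root of $\ell'^{\,m_{ij}}$. We take the residue of \eqref{eq:cone} along the cone over the special fibre of $C_t$. The class $\hat\beta$ contributes nothing, so $\prod\lambda_{ij}^{m_{ij}}$ is an $n$-th power in the function field of this cone.

That field is obtained by adjoining $x_5$ to the function field of the cone over the special fibre of $D_5$. So in the smaller field the product is an $n$-th power times $(x_5^2)^{cn/2}$, for some $c\in\{0,1\}$. The above description of the zeros of $\lambda_{ij}$ remains valid modulo $\ell'$. Since $\ell'$ divides $a$, the function $x_5^2$ has a simple zero at every $s^I$. Comparing orders of vanishing gives
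\[
\sum_{i\in I,\ j\notin I}m_{ij}\equiv cn/2\bmod n\qquad\text{for all }I.
\]
Taking $I=\emptyset$ shows that $c=0$. Hence every $\omega(I)$ is unramified at $\ell'$.

\noindent\textbf{Step 2.} \textit{A class on $D_5$.} We have $2\omega_{ij}=\omega(\{i\})+\omega(\{j\})-\omega(\{i,j\})=0$, so all $\omega_{ij}$ are quadratic. Put $\omega=\sum_{i<j}\omega_{ij}$. By \eqref{eq:cone}, scaling a point of $\hat X$ by $c$ changes the value of $\hat\beta$ by $(\omega,c)$. For $p\notin S$ the class $\hat\beta$ vanishes on the non-empty set $\hat X(\Z_p)$. Taking $c\in\Z_p^\times$ we see that $\omega$ is unramified outside $S$.

Now consider
\[
\gamma=\sum_{i<j}(\omega_{ij},\lambda_{ij})+(\omega,\lambda_{12}\lambda_{13}\lambda_{23}).
\]
It is invariant under scaling, so it defines a Brauer class over the function field of each smooth fibre $D_5$. An even number of $\lambda_{12},\lambda_{13},\lambda_{23}$ vanish at $s^I$, so the residue of $\gamma$ there is $\omega(I)=0$. Hence $\gamma\in\Br D_5$. From $\lambda_{ij}(\xi)=2\xi_i\xi_j$ we get
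\[
\gamma(s)=(\omega,2)+\sum_i(\omega(\{i\}),\xi_i)+(\omega,2)=0.
\]
Equation \eqref{eq:cone} becomes
\begin{equation}\label{eq:cone2}
\beta-\pi_5^*\gamma=\hat\beta+(\omega,\lambda_{12}\lambda_{13}\lambda_{23}).
\end{equation}

\noindent\textbf{Step 3.} \textit{The invariants.} Let $p$ and $t$ be as in (a). By Lemma~\ref{lem:fibres}(c) there is a divisor $z$ of degree $1$ on $C_t$ over $\Q_p$ such that $\pi_{5*}z$ is linearly equivalent to $s$. Since $\beta$ is constant on $C_t$, it is enough to show that $\beta(z)=0$. We have $(\pi_5^*\gamma)(z)=\gamma(s)=0$.

By Proposition~\ref{pro:basepoint}(c) the forms $\lambda_{ij}$ are non-zero modulo $p$. So they do not vanish identically on the special fibre of $C_t$, and the right-hand side of \eqref{eq:cone2} is unramified along that fibre. Thus $\beta-\pi_5^*\gamma$ extends to the smooth proper model of $C_t$ over $\Z_p$, and it vanishes at every closed point of $C_t$. This proves (a).

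For (b), equation \eqref{eq:cone2} gives $\beta(P)=\hat\beta(\xi,\sqrt a)+(\omega,2)$. Both terms have invariant zero at the primes outside $S$. Their sums over $S$ vanish by Proposition~\ref{pro:basepoint}(b) and by reciprocity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:orthogonal}]
Let $\Lambda$ be as in Lemma~\ref{lem:lift}. The exceptional curve over $P$ is a section of $\tilde X_L\to\PP^1_L$, and it meets the fibre over $t_e$ in $\Gamma_e^+$. By Faddeev's exact sequence the restriction of $\beta\in\Lambda$ to this section is
\begin{equation}\label{eq:section}
b_\beta+\sum_e(\partial_e\beta,B_e),\qquad b_\beta\in\Br L,\quad\sum_e\partial_e\beta=0.
\end{equation}
As $\beta$ is algebraic, the character $\partial_e\beta$ of $L$ is also the residue of $\beta_L$ along $\Gamma_e^+$. Let $M\supseteq L$ be a finite Galois extension of $\Q$ which is abelian over $L$ and splits all $\partial_e\beta$.

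We enlarge the datum by good vectors, which does not change $\Tb$. In this way we may assume that $M$ and the $b_\beta$ are unramified outside $T$, and that $\Lambda$ extends to the smooth family of curves $C_t$ over the complement of $\prod B_e=0$ in $\PP^1_{\Z_T}$. Then $\Lambda$ vanishes on $C_t(\Q_p)$ if $p\notin T$ and $t$ is good at $p$. For $v\in T$ choose $x_v\in C_{t_v}(\Q_v)$, with $x_v=P_v$ for $v\in\Tb$.

We claim that there are $\sigma_e\in\Gal(M/L)$ which satisfy \eqref{eq:compatible} and
\begin{equation}\label{eq:sigma}
\sum_e\partial_e\beta(\sigma_e)=-\sum_{v\in T}\inv_v\beta(x_v)\qquad\text{for all }\beta\in\Lambda.
\end{equation}
By duality for the finite abelian group $\Gal(M/L)^{10}$, we have to check the following. If $\beta\in\Lambda$ and if $\chi_e$ are characters of $\Gal(M/\Q)$ which restrict to $\partial_e\beta$, then
\begin{equation}\label{eq:tocheck}
\sum_{v\in T}\Big(\inv_v\beta(x_v)-\sum_e(\chi_e,B_e(t_v))_v\Big)=0.
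\end{equation}
Each $\chi_e$ is determined up to adding $a$, and by Lemma~\ref{lem:initial}(c) this does not affect \eqref{eq:tocheck}. For $5\notin e$ we may therefore take $\chi_e$ to be the residue of $\beta$ along $\Gamma_e^+$. By adding $a$ to $\chi_{15}$ if necessary, we also get $\sum\chi_e=0$. Then
\[
\beta'=\beta-\sum_e(\chi_e,B_e)
\]
is an admissible class to which Lemma~\ref{lem:key} applies. Let $b\in\Br\Q$ be the constant subtracted there. The left-hand side of \eqref{eq:tocheck} is then $\sum_{v\in T}\inv_vb$. For $p\notin T$ both $\beta'$ and $\beta'-b$ vanish on the good fibres, so $\inv_pb=0$. Now \eqref{eq:tocheck} follows from reciprocity, and the claim is proved.

Apply Proposition~\ref{pro:primes} to obtain a realisation $t$ for which $p_e$ has Frobenius conjugate to $\sigma_e$. We choose local points $x'_v$ on $C_t$ as follows. For $v\in\Tb$ we take $P_v$, and for the other $v\in T$ a point close to $x_v$. If $t$ is close enough to the $t_v$, the invariants of $\Lambda$ at these places are the same as at $x_v$. At the real place this holds because $t$ and $t_\infty$ lie in the same component of $U(\mathbb R)$. At $p_e$ we take the image of $P$ under the embedding $L\to\Q_{p_e}$ given by a prime of $L$ with Artin symbol $\sigma_e$. By \eqref{eq:section} the invariant of $\beta$ at this point is $\partial_e\beta(\sigma_e)$. At all remaining primes we take any point. Then \eqref{eq:sigma} says that
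\begin{equation}\label{eq:total}
\sum_v\inv_v\beta(x'_v)=0\qquad\text{for all }\beta\in\Lambda.
\end{equation}

Finally let $\zeta$ be in the kernel of $\Sha(\cuP^\vee)\to\Sha(A)$, and take $y$ and $\beta_y$ as in the proof of Lemma~\ref{lem:lift}. The Picard variety of $\Pic^1_{C_t}$ is $J$, so $y(t)$ defines a class $\tilde\beta\in\Br_1\Pic^1_{C_t}$ up to constants. We may choose it so that it restricts to $\beta_y$ on $C_t\subseteq\Pic^1_{C_t}$. Its restriction to $Z_t$ is a Brauer class associated with $\zeta$. By Manin's theorem \cite[Thm.~6.2.3]{Torsors}, the Cassels--Tate pairing of $[Z_t]$ and $\zeta$ is, up to sign,
\[
\sum_v\inv_v\tilde\beta(z_v)
\]
for any adelic point $(z_v)$ of $Z_t$. At $\Tb$ and at the $p_e$ we can take $z_v=[x'_v]$. At every other prime $y(t)$ vanishes in $\H^1(\Q_p,J)$, so $\tilde\beta$ is constant and $\tilde\beta(z_p)=\beta_y(x'_p)$. Hence the pairing is zero by \eqref{eq:total}.
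\end{proof}

We can now prove the main result.

\begin{thm}\label{thm:main}
For every diagonal quartic del Pezzo surface $X$ over $\Q$, the set $X(\Q)$ is dense in $X(\A_\Q)^{\Br}$.
\end{thm}

\begin{proof}
Assume that $X(\A_\Q)^{\Br}\neq\emptyset$. By the theorem of Salberger and Skorobogatov \cite[Thm.~0.1]{SS}, density follows once $X$ has a rational point. If some $\ep_k$ is a square, then $Q_k\cong\PP^1\times\PP^1$ and $X$ has a conic fibration. In that case $X(\Q)\neq\emptyset$ by \cite{CT90} and \cite{Salberger}.

Otherwise the assumptions of Section~\ref{sec:pencil} hold. Take a datum as in Proposition~\ref{pro:selmer} and a realisation $t$ as in Proposition~\ref{pro:orthogonal}. By Theorem~\ref{thm:converse} the group $\Sha(A)$ is finite of odd order. The isogenous varieties $\cuP$ and $\cuP^\vee$ then have finite Tate--Shafarevich groups, so the Cassels--Tate pairing between these groups is perfect. Moreover, $\varphi$ kills the $2$-primary part of $\Sha(\cuP^\vee)$. So $[Z_t]\in\Sha(\cuP)[2]$ is orthogonal to all of $\Sha(\cuP^\vee)$, and therefore it is zero.

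Thus $\Pic^1_{C_t}$ has a rational point. As $C_t$ is everywhere locally soluble, this point is represented by a divisor defined over $\Q$. So $X$ has a closed point of odd degree. By the theorem of Amer \cite{Amer} and Brumer \cite{Brumer}, an intersection of two quadrics with such a point has a rational point.
\end{proof}

\section{Explicit examples}

Let $X$ be everywhere locally soluble and in the form of Lemma~\ref{lem:normalform}. For each $i$ let $H_i$ be the linear form defining the tangent plane to $Q_i$ at a rational point with non-zero coordinates. By \cite[\S\S3--4]{VAV}, the group $\Br X/\Br_0X$ is generated by the classes
\[
\beta_{ij}=(\ep_i,H_i/H_j),
\]
where $\ep_i$ and $\ep_j$ are non-squares in the same square class. It has order $4$ precisely if three of the $\ep_i$ lie in one non-trivial square class.

\begin{thm}\label{thm:consequences}
Let $X$ be a diagonal quartic del Pezzo surface over $\Q$.
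\begin{enumerate}
\item[(a)] If the $\ep_i$ are pairwise distinct modulo squares, then $X$ satisfies the Hasse principle.
\item[(b)] If $\#\Br X/\Br_0X=4$ and $X(\A_\Q)^\beta\ne\emptyset$ for each of the three non-trivial classes $\beta$, then $X(\Q)\neq\emptyset$.
\item[(c)] There is an algorithm which decides from the coefficients of \eqref{eq:system} whether $X(\Q)\neq\emptyset$.
\end{enumerate}
\end{thm}

\begin{proof}
We apply Theorem~\ref{thm:main}. In (a) the Brauer group is trivial. For (b), if the Brauer--Manin set of a quartic del Pezzo surface is empty then a single class gives an obstruction \cite[Rem.~2 following Lem.~3.4]{CTP}. For (c), the obstruction can be computed by \cite{BBFL}.
\end{proof}

A rational point on the next surface is a non-zero polynomial of degree at most $2$ whose values at $1,\dots,5$ are three squares, followed by $r$ times a square and $p$ times a square.

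\begin{thm}\label{thm:example}
Let $p,r\equiv1\bmod 24$ be primes with $\left(\frac rp\right)=-1$, and let $X$ be given by
\[
\begin{cases}
x_1^2-3x_2^2+3x_3^2-rx_4^2=0;\\
x_2^2-3x_3^2+3rx_4^2-px_5^2=0.
\end{cases}
\]
Then $\#\Br X/\Br_0X=4$, the surface has no conic fibration, and $X(\Q)\neq\emptyset$.
\end{thm}

\begin{proof}
At $2$, $3$ and $\infty$ we have the point $(1:1:1:1/\sqrt r:1/\sqrt p)$. At any other prime, one of the genus $1$ curves $x_4=0$ and $x_5=0$ has good reduction. So $X$ is everywhere locally soluble. We have $\theta_j=j$ and $(\ep_j)=(pr,pr,pr,p,r)$ up to squares. No $\ep_j$ is a square, so there is no conic fibration. The Brauer group has order $4$ and is generated by $\beta_{12}$ and $\beta_{13}$.

Let $i\neq j$ be at most $3$. Write $Q_i$ as $dx_j^2+\Phi=0$, where $\Phi$ is a ternary form. The point of tangency gives $\Phi\cong\langle-d\rangle\perp g\langle1,-pr\rangle$ for some $g\in\Q^\times$. On $Q_i$ the product $H_i\cdot\iota_j^*H_i$ is then $dg$ times a norm from $\Q(\sqrt{pr})$. So $(pr,H_i\cdot\iota_j^*H_i)=(pr,dg)$ is the class of the conic $\Phi=0$. Since $-1$, $2$ and $3$ are squares modulo $p$, the form $\Phi$ is equivalent to $\langle1,r,p\rangle$ over $\Q_p$, up to a scalar. This form is anisotropic, so the class has invariant $\frac12$ at $p$. On the other hand $\iota_i^*H_i=H_i$.

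It follows that $\iota_2$ changes the invariants of $(\beta_{12},\beta_{13})$ at a point of $X(\Q_p)$ by $(\frac12,0)$, and $\iota_3$ changes them by $(0,\frac12)$. So all four pairs of invariants occur at $p$, and $X(\A_\Q)^{\Br}\neq\emptyset$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\end{document}
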